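\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\bE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Zilber Trichotomy in globally valued fields]{The Zilber Trichotomy for minimal types in globally valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
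We prove the Zilber Trichotomy for minimal quantifier-free types over countable existentially closed globally valued fields, in every dimension and every characteristic. The proof combines an equidistribution theorem, which we derive from minimality alone, with the purity of the branch locus.
\end{abstract}

\maketitle

\section{Introduction}

All fields carrying heights in this paper are countable. A \emph{place} $w$ of a field $F$ is a positive real power $|\cdot|_w$ of an absolute value on $F$, possibly the trivial one. For a tuple $f=(f_0,\dots,f_r)$ we put $\|f\|_w=\max_i|f_i|_w$. A \emph{globally valued field} (GVF) is a field $F$ with a height function of the form
$$h(f)=\int\log\|f\|_w\,d\nu(w),$$
where $\nu$ is a Borel measure on the places such that $\log|a|_w$ is integrable, with integral $0$, for each $a\in F^*$; see \cite{BDHS}. Extensions and isomorphisms of GVFs are required to preserve $h$. We write $\hgt(a)=h(1,a)$, and we call $F$ \emph{archimedean} if $\hgt(2)>0$. In a non-archimedean GVF the elements of height $0$ form a subfield, the \emph{constants}.

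Let $x$ be a finite tuple in an extension of a GVF $L$. Its (quantifier-free) \emph{type} over $L$ consists of its locus over $L$ together with the GVF structure on $L(x)$. A sequence of points of a variety is \emph{generic} if each proper closed subset contains only finitely many of its terms. For an algebraically closed $K_0\subset L$, the type is a \emph{limit of $K_0$-points} if its locus has a generic sequence of $K_0$-points $x_i$ with $h(f(x_i))\to h(f(x))$ for every tuple $f$ of nonzero rational functions over $L$. An algebraically closed GVF $K$ is \emph{existentially closed} if every type over $K$ is a limit of $K$-points. The fields $\Qbar$ and $\overline{k(t)}$ with their Weil heights are existentially closed, by theorems of Szachniewicz \cite{Sza} and of Ben Yaacov and Hrushovski \cite{BH}.

A type over $L$ is \emph{non-algebraic} if it has infinitely many realizations in some GVF extension of $L$. A type $p$ over $K$ is \emph{minimal} if it has exactly one non-algebraic extension to each algebraically closed GVF containing $K$.

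\subsection{Statement of the main result}

From now on $K$ is an existentially closed GVF, and $\cl{A}$ denotes the algebraic closure of $K(A)$. We work inside an algebraically closed GVF extension of $K$, which we enlarge when needed. Two tuples $a,b$ are \emph{interalgebraic} over $L$ if $\cl{L,a}=\cl{L,b}$. The word \emph{independent}, applied to tuples or fields, refers to algebraic independence (over $K$, unless another base is named).

Let $p$ be a minimal type over $K$ whose locus has dimension $n$. A \emph{$p$-field} is a field $\cl{b_1,\dots,b_m}$ in which each $b_i$ realizes $p$. We will see that a realization of $p$ either lies in a given $p$-field, or has transcendence degree $n$ over it and realizes the non-algebraic extension of $p$. So the geometry of $p$ is given by algebraic closure in the sense of fields. We call $p$ \emph{trivial} if every realization lying in $\cl{b_1,\dots,b_m}$ lies in some $\cl{b_i}$. A \emph{plane curve} of $p$ is the locus over a $p$-field of a pair of realizations, provided that this locus has dimension $n$. We call $p$ \emph{locally modular} if every plane curve is defined over a field of transcendence degree at most $n$ over $K$; in other words, $p$ has no two-parameter family of plane curves.

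\begin{theorem}\label{main}
Let $p$ be a minimal type over $K$ whose locus has dimension $n$. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $p$ is trivial.
\item[(ii)] $p$ is locally modular and not trivial. Then there are a $p$-field $L$, a connected commutative algebraic group $G$ of dimension $n$ over $L$, a GVF $U\supset L$ and a subgroup $\Gamma\subset G(U)$ of bounded height, such that $\Gamma$ contains infinitely many independent generic points of $G$ over $L$, and each generic point in $\Gamma$ is interalgebraic over $L$ with a realization of $p$. Moreover:
\begin{itemize}
\item either $G=\bG_m$, $K$ is archimedean, and the height vanishes on $\Gamma$;
\item or $G$ is a simple abelian variety and the N\'eron--Tate height vanishes on $\Gamma$;
\item or $G$ is unipotent and $K$ has positive characteristic.
\end{itemize}
\item[(iii)] $p$ is not locally modular. Then $K$ is non-archimedean, $n=1$, and for some $p$-field $L$, a realization of $p$ outside $L$ is interalgebraic over $L$ with a constant.
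\end{enumerate}
\end{theorem}

In particular, every non-trivial minimal type over $\Qbar$ comes from the points of height $0$ on $\bG_m$ or on a simple abelian variety.

\subsection{Brief history of the trichotomy}

Zilber \cite{Zil84} conjectured that a strongly minimal set is trivial, or is governed by a locally modular group, or interprets a field. This fails in general \cite{Hru93}, but it holds for Zariski geometries \cite{HZ96} and has counterparts for differential fields and for difference fields \cite{CH99,CHP02}. These led to Hrushovski's proofs of the Mordell--Lang conjecture over function fields and of the Manin--Mumford conjecture \cite{Hru96,Hru01}. In his lecture on the history of the conjecture, Hrushovski \cite{Hru24} raised the possibility of a further instance for globally valued fields. A model companion for GVFs is only conjectured \cite{BDHS}, and so we have formulated the problem for quantifier-free types. We make no claim about types with quantifiers.

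The earlier results known to us concern the points of height $0$ for a group or a dynamical system given in advance. For abelian varieties the relevant statement is the Bogomolov conjecture. It was proved over $\Qbar$ by Ullmo \cite{Ull98} and Zhang \cite{Zha98}. Over GVFs it was proved by Chen and Moriwaki \cite{CM} in the archimedean case, by Hultberg \cite{Hul} in characteristic $0$, and by Lin, Lu and Yap \cite{LLY} in general. For the canonical height of a rational function over $\Qbar$ which is not a power, Chebyshev or Latt\`es map, triviality amounts to a theorem of Ghioca, Nguyen and Ye \cite{GNY18}; see also \cite{MSW23}, and \cite{MS25} for function fields. In Theorem~\ref{main} no group, endomorphism or metrized line bundle is given. The group in (ii) and the constant in (iii) have to be constructed.

\subsection{Minimal types}

Our proof also identifies the minimal types. Let $F/K$ be finitely generated. A tuple $f$ in $F^*$ defines a morphism to projective space from a suitable normal projective model of $F$; let $H_f$ be the pullback of the hyperplane class. We call $f$ \emph{big} if $H_f$ is big. We write $s\succeq Mf$ if $H_s-MH_f$ is pseudo-effective on a common model. A finitely generated GVF extension $F$ of $K$ is \emph{small} if there are a big tuple $f$, tuples $s_k$ and real numbers $M_k>0$ such that
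\begin{equation}\label{small}
s_k\succeq M_kf\quad\text{and}\quad h(s_k)/M_k\longrightarrow0.
\end{equation}

\begin{theorem}\label{criterion}
Let $p$ be the type over $K$ of a tuple $x$ not contained in $K$. Then $p$ is minimal if and only if $K(x)$ is small and, in every GVF extension, every infinite set of realizations of $p$ is Zariski dense in the locus of $p$. In particular, a type whose locus is a curve is minimal if and only if $K(x)$ is small.
\end{theorem}

For example, take an ample line bundle on a curve over $\Qbar$ with a semipositive adelic metric whose height is non-negative. If a generic sequence has height tending to $0$, then its limit type is small by Zhang's ampleness theorem \cite{Zha95}, hence minimal. Thus Theorem~\ref{main} covers the canonical heights of rational functions, and also the heights of regular compact sets of capacity $1$ symmetric about the real axis, where in general there is no dynamics.

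\subsection{Plan of the paper}

In Section~\ref{sec reduction} we deduce Theorem~\ref{main} from three technical results. Section~\ref{sec measures} describes measures on the places of a compositum, and Section~\ref{sec small} proves equidistribution for small fields. The technical results are then proved in Sections~\ref{sec minimal}, \ref{sec nonmodular} and~\ref{sec conclusion}. The last of these ends with the proof of Theorem~\ref{criterion}.

\section{Reduction to three technical results}\label{sec reduction}

\subsection{Some properties of small fields}

Write $f\otimes g$ for the tuple of all products $f_ig_j$, and $f^{[j]}$ for the tuple of $j$-th powers. Both $h$ and $H$ are additive for $\otimes$, and both are multiplied by $j$ under $f\mapsto f^{[j]}$. If \eqref{small} holds for one big tuple $f$, then it holds for any other tuple after multiplying the $M_k$ by a constant. By passing to powers we may take the $M_k$ to be arbitrarily large integers. It follows that finite extensions of small fields are small, and that a compositum of small subfields of a GVF is small. If $\theta\notin K$ has height $0$, then $K(\theta)$ is small.

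\begin{lemma}\label{vertical}
Let $E\subset F$ be finitely generated GVF extensions of $K$, with $E$ small. Let $s,t$ be tuples in $F^*$ such that $H_s$ and $H_t$ are linearly equivalent on the generic fibre over $E$. For each $\epsilon>0$ there are an integer $N\ge1$ and a tuple $e$ in $E^*$ with $h(e)\le\epsilon N$ and $e\otimes t^{[N]}\succeq Ns$.
\end{lemma}

\begin{proof}
The class $H_s-H_t$ is represented by a vertical divisor, so $g\otimes t\succeq s$ for some tuple $g$ in $E^*$. Choose $e\succeq Ng$ with $h(e)\le\epsilon N$.
\end{proof}

\subsection{The technical results}

Let $p$ be a minimal type over $K$ whose locus has dimension $n$.

\begin{theorem}\label{tech small}
If $x$ realizes $p$, then $K(x)$ is small. If $L$ is the algebraic closure of a small field, then either $x$ lies in $L$, or $x$ has transcendence degree $n$ over $L$ and its type over $L$ is a limit of $K$-points.
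\end{theorem}

\begin{theorem}\label{tech field}
The type $p$ fails to be locally modular if and only if $K$ is non-archimedean and some $p$-field contains an element $\theta\notin K$ of height $0$.
\end{theorem}

\begin{theorem}\label{tech group}
Assume that $p$ is locally modular and not trivial. Then there are a $p$-field $L$, a connected commutative algebraic group $G/L$ of dimension $n$, a GVF $U\supset L$ and a subgroup $\Gamma\subset G(U)$ of bounded height containing infinitely many independent generic points. Each $\gamma\in\Gamma$ which is generic over $L$ is interalgebraic over $L$ with a realization $x_\gamma$ of $p$, and the type of $(\gamma,x_\gamma)$ over $L$ can be taken independent of $\gamma$.
\end{theorem}

\subsection{The main result as a consequence of the technical results}

We use the compactness theorem for GVFs \cite{BDHS} in the following form: given tuples of fixed length and bounded height in extensions of $L$, the types of a subsequence converge to a type over $L$. This means that all heights converge, and that a polynomial equation holds in the limit exactly when it holds eventually.

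\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $p$ is trivial, and let $Z$ be a plane curve, the locus of $(x,y)$ over a $p$-field $L$. If $x$ or $y$ lies in $L$, then $Z$ is defined over $K(x)$ or $K(y)$. Otherwise $y\in\cl{x}$ and $Z$ is defined over $K$. So trivial types are locally modular, and the three cases are exclusive.

Suppose that $p$ is not locally modular. Take $\theta$ as in Theorem~\ref{tech field}, with $\theta\in\cl{b_1,\dots,b_m}$ and $m$ minimal, and put $L=\cl{b_1,\dots,b_{m-1}}$. Then $\cl{L,\theta}$ is the algebraic closure of a small field, and $b_m$ has transcendence degree $n-1$ over it. By Theorem~\ref{tech small}, $b_m\in\cl{L,\theta}$. This proves (iii).

In the remaining case take $L,G,\Gamma$ from Theorem~\ref{tech group}, and let $\gamma\in\Gamma$ be generic. Assume first that $G$ is not unipotent. Then there is a surjective homomorphism $\chi:G\to G'$, with $G'$ equal to $\bG_m$ or to a simple abelian variety. The multiples of $g=\chi(\gamma)$ have bounded height. Let $E$ be a small field with algebraic closure $L$ over which $G'$ is defined.

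We claim that $E(g)$ is small. For $G'=\bG_m$ this holds because $\hgt(g)=0$. For an abelian variety, take a projective embedding $\iota$ by a symmetric line bundle and a big tuple $e_0$ in $E^*$. Then $f=\iota(g)\otimes e_0$ is big, and Lemma~\ref{vertical} applies to $t=\iota(kg)$ and $s=f^{[k^2]}$. Since $h(t)$ is bounded as $k\to\infty$, the claim follows.

Theorem~\ref{tech small} now gives $x_\gamma\in\cl{L,g}$. So $\chi$ is an isogeny, and $G$ is itself $\bG_m$ or a simple abelian variety. The canonical height vanishes on any subgroup of bounded height. If $G=\bG_m$, then $K$ is archimedean by Theorem~\ref{tech field}.

Finally assume that $G$ is unipotent and that $K$ has characteristic $0$. Let $\chi:G\to\bG_a$ be surjective. Since $\hgt(j\chi(\gamma))$ is bounded for $j\ge1$, so is $\hgt(j)$; hence $K$ is non-archimedean. Each $j\gamma$ is generic. Let $(\lambda,\gamma',x')$ realize a limit over $\cl{L,\gamma}$ of the types of $(j,j\gamma,x_{j\gamma})$. Then $\lambda\notin K$ has height $0$, the tuple $x'$ realizes $p$, we have $\gamma'\in\cl{L,x'}$, and $\chi(\gamma')=\lambda\chi(\gamma)$. So $\lambda$ lies in a $p$-field, contrary to Theorem~\ref{tech field}.
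\end{proof}

\subsection{Strategy for the proof}

If $K(x)$ is not small, then the product formula leaves enough room to perturb the non-algebraic extension of $p$; this gives Theorem~\ref{tech small}. For small fields we prove a form of the equidistribution theorems of Yuan \cite{Yua08} and of Chambert-Loir and Thuillier \cite{CLT09}, using only Schmidt's heights of subspaces \cite{Sch67}.

The main work is Theorem~\ref{tech field}. At places which are nontrivial on $K$ we compute one measure in two ways, as is done in \cite{Ull98,Zha98} and, for hypersurfaces of $(\bP^1)^m$, in \cite{GNY18}. A variance computation shows that the local measures of $p$ have finite support, which excludes archimedean places. At places which are trivial on $K$ we find a divisor carrying no mass, by studying a map that contracts a diagonal. Lin, Lu and Yap \cite{LLY} obtain a divisor of height $0$ in this way from the difference map of an abelian variety, and purity was used for Zilber's restricted trichotomy by Castle \cite{Cas24}. The theorem of the square turns our divisor into a function, and a norm of that function yields a constant.

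\section{Measures on the places of a compositum}\label{sec measures}

\subsection{Normalized measures}

The height of a GVF determines the integral of every non-negative Borel function on places which is homogeneous of degree $1$ under $|\cdot|\mapsto|\cdot|^t$. So it determines $\nu$, off the trivial place, up to rescaling places and adjusting their masses \cite[Theorem~7.7]{BDHS}. A nontrivial place is an \emph{atom} if the set of its powers has positive measure. The restriction of an atom to a subfield is an atom unless it is trivial. We also recall that every GVF has an existentially closed extension, by the usual union of a chain.

Enumerate $K^*$. For $F\supset K$ let $\Omega(F)$ be the set of places of $F$ which are nontrivial on $K$, normalized so that $|\log|a|_w|=1$ for the first $a\in K^*$ with $|a|_w\ne1$. A GVF structure on $F$ determines a $\sigma$-finite measure $\nu$ on $\Omega(F)$, compatibly with restriction to subfields containing $K$. We write $\bE_L$ for the conditional expectation with respect to $w|_L$. The remaining places are called \emph{$K$-trivial}; they are non-archimedean.

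\subsection{Free copies}

Let $K\subset K_0\subset L$, and suppose that the type of $y$ over $K_0$ is a limit of $K_0$-points $y_i$. The sequence $y_i$ is still generic over $L$, and a subsequence converges over $L$. A realization of the limit is a \emph{free copy} of $y$ over $L$, relative to $K_0$ (by default $K_0=K$). It has the same type as $y$ over $K_0$ and is independent from $L$ over $K_0$. Iterating the construction shows that a limit of points with positive-dimensional locus is non-algebraic.

Let $v,v'$ be places of $L$ and $F$ with the same nontrivial restriction to $K$. In the non-archimedean case, the seminorm $v\otimes v'$ on $L\otimes_KF$ sends $u$ to the infimum of $\max_a|c_a|_v|s_a|_{v'}$ over all expressions $u=\sum c_a\otimes s_a$. In the archimedean case $v\otimes v'$ is defined by complex embeddings of $L$ and $F$ which induce $v,v'$ and agree on $K$.

\begin{lemma}\label{local}
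Let $K\subset K_0\subset L$, and assume that the type of $y$ over $L$ is a limit of $K_0$-points.
\begin{enumerate}
\item[(a)] If $\varphi$ is a bounded Borel function on $\Omega(K_0(y))$, then $\bE_L\varphi=\bE_{K_0}\varphi$.
\item[(b)] If $K_0=K$, then $w=w|_L\otimes w|_{K(y)}$ for almost every $w\in\Omega(L(y))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_i$ be the approximating points. Fix $a\in K^*$ and tuples $f$ in $L(y)^*$ and $c$ in $L^*$. If $\varphi$ is continuous with compact support, then
$$|\log|a|_w|\cdot\varphi\left(\frac{(\log|f|_w,\ \log|c|_w)}{|\log|a|_w|}\right)$$
is a continuous homogeneous function of the logarithms involved. It is approximated uniformly on the unit sphere by piecewise linear functions whose integrals are linear combinations of heights. So its integral at $y_i$ tends to its integral at $y$. The total mass of $|\log|a|_w|\,d\nu$ does not vary, so the same holds for bounded continuous $\varphi$. Approximating in $L^1$ by functions of finitely many $\log|c|_w$, we obtain
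\begin{equation}\label{stable}
\int_{\Omega(L)}\varphi(\log|f(y_i)|_w)\chi(w)\,d\nu\longrightarrow\int_{\Omega(L(y))}\varphi(\log|f(y)|_w)\chi(w|_L)\,d\nu
\end{equation}
for all bounded continuous $\varphi$ and integrable $\chi$. If $f$ lies in $K_0(y)$, the left side does not change when $\chi$ is replaced by $\bE_{K_0}\chi$. Hence neither does the right side, and (a) follows by a monotone class argument.

Part (b) is clear at archimedean places. At the others we have $w\le w|_L\otimes w|_{K(y)}$. Write $u=\sum c_as_a(y)$, where the $c_a$ form a basis of a $K$-subspace $C\subset L$, and fix rational numbers $t,\eta\in(0,1)$. For each non-archimedean $w\in\Omega(L)$, the norm
$$\sum\lambda_ac_a\longmapsto\max\left(\left|\sum\lambda_ac_a\right|_w,\ \eta\|\lambda\|_w\right)$$
on $C$ is equivalent to the sup norm, so it has a $t$-orthogonal basis $(c'_a)$ \cite[\S2.6]{BGR84}. There are only countably many bases. Write $u=\sum c'_as'_a(y)$. On the Borel set of places for which $(c'_a)$ is $t$-orthogonal, we have
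$$\max\bigl(|u(y_i)|_w,\ \eta\|s(y_i)\|_w\bigr)\ge t\max_a|c'_a|_w|s'_a(y_i)|_w.$$
By \eqref{stable}, this closed condition holds with $y$ in place of $y_i$ almost everywhere above that set. Now let $\eta\to0$ and $t\to1$.
\end{proof}

\subsection{Completing a measure}\label{subsec completing}

Let $F$ and $L$ be GVF extensions of $K$, with $F$ finitely generated. Then $R=L\otimes_KF$ is a regular Noetherian domain; let $LF$ be its fraction field. Each prime $\fp\subset R$ of height $1$ gives a place $e^{-\ord_\fp}$ which is trivial on $L$ and on $F$.

\begin{lemma}\label{complete}
Let $\nu'$ be a measure on the places of $LF$ which induces the given heights on $L$ and $F$. Assume that $\log|u|_w$ is integrable, with non-negative integral, for every nonzero $u\in R$. Then adding suitable masses at the places $e^{-\ord_\fp}$ turns $\nu'$ into a GVF structure on $LF$ extending those of $L$ and $F$.
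\end{lemma}

\begin{proof}
Since $R$ is normal, $\dv(u)\mapsto\int\log|u|_w\,d\nu'$ is a well-defined additive function on principal divisors, non-negative on the effective ones. Every divisor of $R$ is bounded above by a principal divisor. By the extension theorem of M.~Riesz, there are $m_\fp\ge0$ with $\int\log|u|_w\,d\nu'=\sum m_\fp\ord_\fp(u)$ for all $u$. These are the required masses.
\end{proof}

Write a nonzero $u\in R$ as $\sum c_a\otimes s_a$ with as few terms as possible. A $K$-trivial place $v$ of $L$ has a \emph{Gauss extension} to $LF$, given by $|u|=\|c\|_v$; it is multiplicative because $K$ is algebraically closed. Likewise a $K$-trivial place $v$ of $F$ has the Gauss extension $|u|=\|s\|_v$.

Suppose that $\nu$ defines a GVF structure on $LF$ extending those of $L$ and $F$. Let $\nu^\natural$ be the sum of $\nu|_{\Omega(LF)}$ and of the Gauss extensions of the $K$-trivial parts of the measures of $L$ and of $F$. It induces the given heights on $L$ and $F$. By the product formula,
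\begin{equation}\label{defect}
m(u):=\int\log|u|_w\,d\nu^\natural=\int_{K\text{-trivial}}\log\frac{\|c\|_w\|s\|_w}{|u|_w}\,d\nu.
\end{equation}
The last integrand is non-negative, so Lemma~\ref{complete} applies to $\nu^\natural$.

\section{Small fields and equidistribution}\label{sec small}

\subsection{Comparing two heights}

\begin{lemma}\label{compare}
Let $F/K$ be finitely generated of transcendence degree $n\ge1$, and let $h,h'$ be two GVF structures on $F$ extending that of $K$. Let $f=(1,f_1,\dots,f_r)$, and let $s\succeq Mf$ be a big tuple, where $M>0$. If $\gamma>0$ and $\kappa=(1+\gamma)^n$ satisfies $r(\kappa-1)<1$, then
$$\bigl(1-r(\kappa-1)\bigr)\left(h'(f)-\frac{h'(s)}{\gamma M}\right)\le\kappa\left(h(f)+\frac{r\,h(s)}{\gamma M}\right).$$
\end{lemma}

\begin{proof}
We may assume that $\gamma M$ is rational. Let $l\to\infty$ through integers for which $j=\gamma Ml$ is an integer. Let $e$ be a basis of $F$ over the field generated by $K$ and the ratios of the entries of $s$. Let $W$ be the $K$-span of the products of an entry of $e$ with a monomial of degree $l$ in $s$. Let $\sigma$ be a basis of $W$ made of such products. Then
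\begin{equation}\label{W}
N:=\dim W\sim H_s^n\,l^n/n!,\qquad h(\sigma)\le l\,h(s)+O(1),
\end{equation}
and similarly for $h'$. Put $f_0=1$. The space $W^+=\sum_af_a^jW$ consists of sections of $lH_s+jH_f+H_e$, so $N^+:=\dim W^+\le(\kappa+o(1))N$ by the monotonicity of volumes. Let
$$\Lambda=\{(u_0,\dots,u_r)\in W^{r+1}:u_a=f_a^ju_0\text{ for all }a\}.$$
Its dimension $N_0$ is at least $N-r(N^+-N)$.

Using $\sigma$, view $\Lambda$ as a subspace of $K^{r+1}\otimes K^N$. Let $h_2(\Lambda)$ be the height of its Pl\"ucker coordinates, computed with Euclidean norms at the archimedean places. This number depends on neither $h$ nor $h'$. Changing from sup norms to Euclidean norms changes the height of a vector of length $N$ by $O(\log N)$. Let $\varepsilon_0,\dots,\varepsilon_r$ be the coordinate forms on $K^{r+1}$, and regard $\sigma(z)$ as the linear form on $W$ given by evaluation at a $K$-point $z$ of a model of $F$.

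Since $K$ is existentially closed, the $K$-points $z$ at which the heights of $f^{[j]}(z)$ and $\sigma(z)$ are within $1$ of $jh'(f)$ and $h'(\sigma)$ are Zariski dense. Choose such points $z_1,\dots,z_{N_0}$ so that the forms $\varepsilon_0\otimes\sigma(z_i)$ are linearly independent on $\Lambda$, and let $\Delta\ne0$ be their determinant on a basis of $\Lambda$. For any indices $a(i)$, the determinant of the forms $\varepsilon_{a(i)}\otimes\sigma(z_i)$ is $\Delta\prod_if_{a(i)}(z_i)^j$. At each place choose the $a(i)$ maximizing its absolute value and apply Hadamard's inequality. The product formula for $\Delta$ then gives
$$N_0\bigl(jh'(f)-h'(\sigma)-O(\log l)\bigr)\le h_2(\Lambda).$$

Next choose $N^+$ points $z_i$ approximating $h$ in the same way, such that no nonzero element of $W^+$ vanishes at all of them. The forms $(\varepsilon_a-f_a(z_i)^j\varepsilon_0)\otimes\sigma(z_i)$ span the annihilator of $\Lambda$, which has the same height as $\Lambda$. Extract a basis and group its members according to $i$. If the indices $a$ in the $i$-th group form the set $A$, then at each place the wedge product of the group has norm
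$$\|(1,(f_a(z_i)^j)_{a\in A})\|\cdot\|\sigma(z_i)\|^{\#A}.$$
The norm of a wedge product of decomposable multivectors is at most the product of their norms. Therefore
$$h_2(\Lambda)\le N^+\bigl(jh(f)+r\,h(\sigma)+O(\log l)\bigr).$$
Compare the two bounds, divide by $jN$ and let $l\to\infty$.
\end{proof}

Using the lemma in both directions and letting $\gamma\to0$, we see that if $(s_k,M_k)$ satisfies \eqref{small} and $h_k$ are GVF structures on $F$ extending that of $K$, then
\begin{equation}\label{converge}
h_k(s_k)/M_k\to0\quad\Longrightarrow\quad h_k(g)\to h(g)\text{ for every tuple }g.
\end{equation}

\begin{corollary}\label{unique}
Let $F_1,\dots,F_m$ be small subfields of a GVF, and let $E$ be a subfield algebraic over their compositum and containing it. A $K$-embedding of $E$ into a GVF which preserves heights on each $F_i$ preserves heights on $E$.
\end{corollary}

\begin{proof}
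For a finite extension of the compositum, the tuples in \eqref{small} can be taken to be tensor products of tuples from the $F_i$. Their heights are preserved, so \eqref{converge} applies to the pulled back height.
\end{proof}

In particular, if $F$ is an algebraic extension of a small field, then $\mathrm{Aut}(\overline F/F)$ preserves heights. This group is transitive on the extensions of a place of $F$. So \emph{every extension of an atom of $F$ to a finite extension of $F$ is an atom}.

\begin{corollary}\label{normal form}
Let $F$ be small, let $L$ be an algebraic extension of a small field, and assume that $F$ and $L$ are independent. Then almost every $K$-trivial place of $LF$ is the Gauss extension of a place of $L$ or of $F$, or is an atom equivalent to some $e^{-\ord_\fp}$.
\end{corollary}

\begin{proof}
This holds for the structure obtained by applying Lemma~\ref{complete} to $\nu^\natural$. By Corollary~\ref{unique}, that structure is the given one.
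\end{proof}

\subsection{Approximation by points}

\begin{proposition}\label{approx}
Let $L$ be the algebraic closure of a small field, and let $y$ be a tuple in a GVF containing $L$ such that $K(y)$ is small. Then the type of $y$ over $L$ is a limit of $L$-points.
\end{proposition}

\begin{proof}
Let $V$ be the locus of $y$ over $L$; we may assume $k=\dim V\ge1$. It suffices to approximate the heights of finitely many tuples by points outside a given proper closed subset. Choose a small field $E$ with algebraic closure $L$ over which $V$ and these tuples are defined. Then $F=E(y)$ is small. Fix a big tuple $f$ in $F^*$ and $\epsilon>0$, and take $s\succeq Mf$ with $h(s)\le\epsilon M$.

Tuples of roots of unity are Zariski dense. So there are linear combinations $t_0,\dots,t_k$ of the entries of $s$, with roots of unity as coefficients, which have no common zero as sections of $H_s$ on the generic fibre over $E$. The difference $h(t)-h(s)$ is bounded above in terms of the length of $s$. After first replacing $(s,M)$ by $(s^{[j]},jM)$ with $j$ large, we may assume $h(t)\le2\epsilon M$. Lemma~\ref{vertical} gives $N$ and a tuple $e$ in $E^*$ with $h(e)\le\epsilon MN$ and
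$$s':=e\otimes t^{[N]}\succeq MNf.$$

The map $t:V\dashrightarrow\bP^k$ is dominant and generically finite. Take a generic sequence in $V(L)$ at which all the ratios $t_a/t_0$ are roots of unity. Its heights are bounded, since each coordinate is algebraic over $L(t_a/t_0:a\le k)$. A subsequence converges to a GVF structure $h'$ on $L(y)$ with $h'(t)=0$. Both $h(s')$ and $h'(s')$ are at most $3\epsilon MN$. By \eqref{converge}, $h'$ tends to $h$ on the given tuples as $\epsilon\to0$.
\end{proof}

\section{Minimal types are small}\label{sec minimal}

From here on $p$ is a minimal type, realized by $x$. We fix a normal projective model $X$ of $F=K(x)$, of dimension $n$, embedded by a tuple $f$. We regard the realizations of $p$ as points of $X$.

\subsection{Perturbing the non-algebraic extension}

Let $L_0$ be an algebraically closed GVF of large transcendence degree over $K$. Let $Y$ be a prime divisor of $X_{L_0}$, chosen as a hyperplane section generic over $K$ if $n\ge2$, and as a point generic over $K$ if $n=1$. Then $\ord_Y$ is trivial on $F$. On every normal model over $K$ dominating $X$, the strict transform of $Y$ is numerically equivalent to $\rho H_f$, for a fixed $\rho>0$.

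Take any GVF structure on the rational function field $L_0(T)$ extending $L_0$, for instance a limit of roots of unity, and add mass $1$ at $e^{-\ord_c}$ for each $c\in\bP^1(L_0)$. Let $L$ be an existentially closed extension of the result. There is then a set $\Sigma$ of nontrivial places of $L$, all trivial on $L_0$, of finite positive measure; after rescaling we assume that this measure is $1$.

Let $x$ be a free copy over $L$, and use the notation of Subsection~\ref{subsec completing}. For $u=\sum c_a\otimes s_a$, let $M(u)$ be the largest value of $\ord_Y$ on a nonzero $L_0$-linear combination of the $s_a$. Such a combination is a section of $H_s$, so
\begin{equation}\label{dominates}
s\succeq\rho M(u)f.
\end{equation}

\begin{lemma}\label{perturb}
For every $\epsilon>0$ there is a nonzero $u\in L\otimes_KF$ with $m(u)<\epsilon M(u)$.
\end{lemma}

\begin{proof}
For $w\in\Sigma$, let $w_\epsilon$ be the tensor product, over the trivially valued field $L_0$, of $w$ and the place $e^{-\epsilon\ord_Y}$ of $L_0F$. It is multiplicative, because its graded ring is a tensor product of domains over the algebraically closed field $L_0$. So it defines a place of $LF$ which extends $w$ and is trivial on $F$. On the $L_0$-span of the $s_a$, the nonzero values of $e^{-\epsilon\ord_Y}$ lie in $[e^{-\epsilon M(u)},1]$. Hence
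$$e^{-\epsilon M(u)}\|c\|_w\le|u|_{w_\epsilon}\le\|c\|_w.$$
Let $\nu'$ be obtained from $\nu^\natural$ by replacing the Gauss extension of each $w\in\Sigma$ with $w_\epsilon$. Then $\int\log|u|\,d\nu'\ge m(u)-\epsilon M(u)$.

If the lemma fails, then Lemma~\ref{complete} applies to both $\nu^\natural$ and $\nu'$, and gives two extensions of $p$ to $L$. They are different: above $\Sigma$, almost all places are trivial on $L_0F$ for the first and nontrivial on $L_0F$ for the second. Both are non-algebraic, because $L$ is existentially closed. This contradicts minimality.
\end{proof}

\subsection{Constructing tuples of small height}

\begin{proof}[Proof of Theorem~\ref{tech small}]
Take $u=\sum c_a\otimes s_a$ as in Lemma~\ref{perturb}. Let $x'$ be a free copy of $x$ over $K(x)$. Let $c^{(1)},c^{(2)},\dots$ be free copies of $c$, each over $K(x,x')$ and the preceding ones. Put
$$u_i=\sum_ac_a^{(i)}s_a,\qquad g_i=u_i(x)/u_i(x').$$
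Choose disjoint sets $I_0,\dots,I_n$ of $k$ indices each, and let $S_b=\prod_{i\in I_b}g_i$. Then
\begin{equation}\label{height S}
h(S_0,\dots,S_n)\le\sum_{b=1}^n\int\bigl|\log|S_b/S_0|_w\bigr|\,d\nu.
\end{equation}

Consider first the places nontrivial on $K$. By Lemma~\ref{local}, the integrable functions $\log|g_i|_w$ are independent and identically distributed conditionally on $w|_{K(x,x')}$. By the law of large numbers and dominated convergence, these places contribute $o(k)$ to \eqref{height S}.

At a $K$-trivial place we have
$$\log|g_i|_w=\log\|s(x)\|_w-\log\|s(x')\|_w-\delta_i(w)+\delta_i'(w),$$
where $\delta_i,\delta_i'\ge0$ are the integrands of \eqref{defect} for $u_i(x)$ and $u_i(x')$. By Lemma~\ref{local}, the measure $\nu^\natural$ is the same for the three pairs $(c,x)$, $(c^{(i)},x)$ and $(c^{(i)},x')$. So $\delta_i$ and $\delta_i'$ both have integral $m(u)$. The first two terms cancel in $S_b/S_0$. Therefore, for large $k$,
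$$h(S_0,\dots,S_n)\le4nk\,m(u)+o(k)<4nk\,\epsilon M(u).$$

The $S_b$ are sections of $kH_s$ with coefficients depending on $x'$ and the $c^{(i)}$. The entries of $c^{(i)}$ are linearly independent over $\cl{c^{(1)},\dots,c^{(i-1)}}$, so $u_i$ does not vanish identically on any subvariety defined over that field. Hence no $n+1$ of the $u_i$ have a common zero, and neither do $S_0,\dots,S_n$.

Now replace the $c^{(i)}$, starting from the last, and then $x'$, by approximating $K$-points. We can do this keeping the strict height inequality and the absence of common zeros. We obtain a tuple $S$ in $F^*$ with $H_S=kH_s$ and $h(S)<4nk\epsilon M(u)$. By \eqref{dominates} we have $S\succeq k\rho M(u)f$. As $\epsilon$ is arbitrary, $F$ is small.

For the second assertion, let $L$ be the algebraic closure of a small field, and assume that $x$ does not lie in $L$. By Proposition~\ref{approx}, its type over $L$ is non-algebraic. By minimality it is the type of a free copy.
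\end{proof}

Thus transcendence degrees between $p$-fields are multiples of $n$, and every $p$-field is $\cl{b}$ for a tuple $b$ of independent realizations. By Corollary~\ref{unique}, any $K$-embedding of $\cl{b}$ which sends the members of $b$ to realizations of $p$ preserves heights, and so sends all realizations to realizations. We refer to this as \emph{homogeneity}. By Proposition~\ref{approx}, tuples of realizations have free copies relative to any $p$-field.

\subsection{Constants give large families of curves}

\begin{lemma}\label{transfer}
Assume that $p$ is locally modular. Let $L\subset L'$ be $p$-fields, and let $\alpha,\beta$ be tuples, each interalgebraic over $L$ with a realization of $p$. If the locus of $(\alpha,\beta)$ over $L'$ has dimension $n$, then it is defined over a field of transcendence degree at most $n$ over $L$.
\end{lemma}

\begin{proof}
The two realizations define a plane curve over $L'$. If $c$ generates its field of definition, then $(\alpha,\beta)$ already has transcendence degree $n$ over $\cl{L,c}$.
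\end{proof}

We can now prove the ``if'' part of Theorem~\ref{tech field}. Let $K$ be non-archimedean, and let $\theta\notin K$ be an element of height $0$ in a $p$-field. As in the proof of Theorem~\ref{main}, it follows from Theorem~\ref{tech small} that $n=1$ and that $\theta$ is interalgebraic with a realization over some $p$-field $L$ not containing $\theta$. If $\theta'\notin L$ also has height $0$, then $\theta\mapsto\theta'$ preserves heights on $K(\theta)$, by \eqref{converge}. By Corollary~\ref{unique}, $\theta'$ is also interalgebraic over $L$ with a realization.

Take $\theta_1,\theta_2,\theta_3$ of height $0$ and independent over $L$. Then $\theta_1\theta_3+\theta_2$ has height $0$. The locus of $(\theta_3,\theta_1\theta_3+\theta_2)$ over $\cl{L,\theta_1,\theta_2}$ is a line whose field of definition contains $\theta_1$ and $\theta_2$. By Lemma~\ref{transfer}, $p$ is not locally modular.

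\section{Types having a large family of plane curves}\label{sec nonmodular}

In this section we prove the ``only if'' part of Theorem~\ref{tech field}, one step in each subsection.

\subsection{The family of curves}

Let $B=\cl{b}$, where $b=(b_1,\dots,b_m)$ consists of independent realizations. Let $Z$ be the locus over $B$ of a pair of realizations $a=(x,y)$. Assume that $Z$ is a plane curve which is not defined over any field of transcendence degree at most $n$ over $K$. Then
\begin{equation}\label{not defined}
Z\text{ is not defined over }\cl{a},
\end{equation}
since otherwise its field of definition would have transcendence degree $\trdeg(a)-n\le n$. It follows that $x$ and $y$ are independent and that neither lies in $B$. So both projections $Z\to X$ are dominant and generically finite.

Let $a'=(x',y')$ be a free copy of $a$ over $\cl{b,a}$ relative to $B$. By \eqref{not defined}, the transcendence degree of $a'$ over $\cl{a}$ exceeds $n$. It is a multiple of $n$, so
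\begin{equation}\label{four}
x,\ y,\ x',\ y'\text{ are independent.}
\end{equation}
By homogeneity we may move $b$ so that it is independent from any given $p$-field, and we may take for $x$ any realization outside $B$.

\subsection{The local measures}

Let $(\mu_v)_{v\in\Omega(K)}$ be the disintegration into probability measures of the measure of $p$ on $\Omega(F)$. For a realization $z$, we regard $w|_{K(z)}$ as a place of $F$. Let $y_1,\dots,y_d$ be the distinct conjugates of $y$ over $B(x)$. They realize $p$.

\begin{lemma}\label{variance}
For almost every place $w$ nontrivial on $K$, with $v=w|_K$, we have
$$\mu_v=\frac1d\sum_{i=1}^d\delta_{w|_{K(y_i)}}.$$
Moreover, $K$ is non-archimedean.
\end{lemma}

\begin{proof}
Let $\varphi,\psi$ be bounded Borel functions on $\Omega(F)$ with $\bE_K\varphi=0$. Write $\varphi(y)$ for $\varphi(w|_{K(y)})$, and so on. Put $\Phi=\bE_B[\varphi(y)\psi(x)]$. Lemma~\ref{local}(a), with $K_0=B$, gives
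$$\Phi^2=\bE_B[\varphi(y)\psi(x)\varphi(y')\psi(x')].$$
By \eqref{four} and Theorem~\ref{tech small}, the type of $y'$ over $\cl{x,y,x'}$ is a limit of $K$-points. So Lemma~\ref{local}(a), with $K_0=K$, gives $\bE_K[\Phi^2]=0$. Thus $\Phi=0$ for every $\psi$. By Lemma~\ref{local}(b), $w|_{B(x)}$ is determined by $w|_B$ and $w|_{K(x)}$. Hence $\bE_{B(x)}\varphi(y)=0$.

Automorphisms over $B(x)$ preserve the measure and are transitive on the extensions of each place. So $\bE_{B(x)}\varphi(y)=\frac1d\sum_i\varphi(y_i)$. Applying this to $\varphi_0-\bE_K\varphi_0$, for the indicator functions $\varphi_0$ of a countable generating algebra, proves the formula.

Conditionally on $v$, the places $w|_{K(y)}$ and $w|_{K(y')}$ are independent with law $\mu_v$. So they are equal with probability at least $1/d$. At an archimedean place, equality would mean that a complex embedding sends the distinct tuples $y$ and $y'$ to the same point. Hence the archimedean places have measure $0$.
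\end{proof}

\subsection{A divisor without mass}

Let $L$ be a $p$-field and let $z$ be a realization outside $L$. A prime divisor $D$ of $X_L$ is \emph{null} if it is not defined over $K$ and $e^{-\ord_D}$ is not an atom of $L(z)$. This does not depend on $z$. A null divisor remains null over any larger $p$-field, and the embeddings provided by homogeneity send null divisors to null divisors.

\begin{proposition}\label{null}
There is a null divisor over some $p$-field.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{null} when $n=1$]
Let $\omega$ be the mass of $e^{-\ord_\Delta}$ in $K(z_1,z_2)$, where $z_1,z_2$ are independent realizations, $\Delta\subset X^2$ is the diagonal, and all powers of this place are rescaled to it. Take a big tuple $s$, and take $\sigma$ and $N$ as in \eqref{W}. For independent realizations $z_1,\dots,z_N$, the determinant $\det(\sigma_j(z_i))$ is nonzero. At almost every place its absolute value is at most $\prod_i\|\sigma(z_i)\|_w$. As a section on $X^N$ it vanishes along all $\binom N2$ diagonals. So at a $K$-trivial place the bound improves by the absolute values of local equations of these diagonals at the centre of the place. The product formula gives
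$$\binom N2\omega\le N\,h(\sigma).$$
By \eqref{W}, we get $\omega\le2h(s)/\deg H_s$. Since $F$ is small, $\omega=0$. Hence the point $z_2$ is a null divisor over $\cl{z_2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{null} when $n\ge2$]
Assume that there is no null divisor. Let $z_1,\dots,z_k$ be independent realizations, and call a prime divisor $D\subset X^k$ \emph{horizontal} if it dominates each factor. Such a $D$ dominates the product of all the factors but one, say the $i$-th. It then gives a prime divisor of $X$ over $\cl{z_j:j\ne i}$ which is not defined over $K$. Therefore
\begin{equation}\label{all atoms}
e^{-\ord_D}\text{ is an atom of }K(z_1,\dots,z_k)\text{ for every horizontal }D.
\end{equation}

Let $A=\cl{a}$, and let $b'$ be a free copy of $b$ over $\cl{a,b}$ relative to $A$. Order $b$ so that $x,y,b_1,\dots,b_{m-1}$ are independent, and write $b_*=(b_1,\dots,b_{m-1})$. Then $(a,b_*,b'_*)$ consists of $2m$ independent realizations, and $b_m,b_m'$ are algebraic over it.

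We also have $a\in\cl{b,b'}$. Otherwise the loci of $a$ over $\cl{b}$, $\cl{b'}$ and $\cl{b,b'}$ would all have dimension $n$ and so coincide. Then $Z$ would be defined over $\cl{b}\cap\cl{b'}\subset A$, contrary to \eqref{not defined}. It follows that $(b,b')$ also consists of $2m$ independent realizations. Put $E=K(b,b')$.

\begin{claim}\label{unramified}
There is a tuple $\bar a$ with $\cl{\bar a}=A$ such that $E(\bar a)/E$ is separable and is unramified at every horizontal divisor of $X^{2m}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{unramified}]
Let $\tilde E$ be a normal closure of $E(a)/E$. Let $w$ be a place of $\tilde E$ above a horizontal divisor; it is an atom, by \eqref{all atoms}. If $\tau$ lies in its inertia group, then $x$ and $\tau x$ have the same reduction at $w$. Suppose that the realizations $x$ and $\tau x$ are independent. Then $w$ restricts to a $K$-trivial atom of $K(x,\tau x)$ whose centre on $X^2$ lies in the diagonal. By Corollary~\ref{normal form}, this centre is a divisor or has the form $C\times X$ or $X\times C$. Since $n\ge2$, this is impossible. So $\tau x\in\cl{x}$.

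Hence $\tau$ permutes the finite set of those conjugates of $x$ over $E$ which lie in $\cl{x}$. Let $\bar x$ be the Chow point of this set. It is fixed by all these inertia groups, and $\cl{\bar x}=\cl{x}$. Define $\bar y$ in the same way. We take $\bar a=(\bar x,\bar y)$; in positive characteristic we apply a high power of Frobenius to its coordinates, to make them separable over $E$.
\end{proof}

Let $\cO$ be the local ring of $X^m\times X^m$ at the generic point of the diagonal. It is a regular local ring and a localization of $K(b)\otimes_KK(b')$, and its primes of height $1$ are horizontal. By the claim and the purity of the branch locus \cite[Expos\'e~X, 3.1]{SGA1}, the integral closure $\cO'$ of $\cO$ in $E(\bar a)$ is \'etale over $\cO$. So $\cO'$ is regular.

Let $Q$ be the locus of $\bar a$ over $K$, and let $V\subset Q\times X^m\times X^m$ be the locus of $(\bar a,b,b')$ over $K$. Since $b,b'$ are independent over $A$ and have the same locus over $A$, the variety $V$ contains $(\bar a,b,b)$. Let $\zeta$ be a point of the normalization of $V$ above the corresponding scheme point. The normal local ring $\cO_\zeta$ dominates a localization $\cO''$ of $\cO'$ at a maximal ideal. The residue field of $\cO''$ is finite over $K(b)$, while that of $\cO_\zeta$ contains $K(\bar a,b)$. So $\cO_\zeta\ne\cO''$.

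Write an element of $\cO_\zeta\setminus\cO''$ as $\alpha/\beta$, with $\alpha,\beta$ coprime in the factorial ring $\cO''$. Then $\beta$ is not a unit of $\cO_\zeta$. Let $\mathfrak q\subset\cO_\zeta$ be a prime of height $1$ containing $\beta$, and let $w=e^{-\ord_{\mathfrak q}}$. This place is trivial on $K(\bar a)$, $K(b)$ and $K(b')$, because these fields lie in $\cO_\zeta$. The prime $\mathfrak q$ contains both $\alpha$ and $\beta$. So its contraction to $\cO''$, and hence to $\cO$, has height at least $2$. By Corollary~\ref{normal form}, the nontrivial place $w|_E$ is not an atom.

On the other hand, $b_m$ is algebraic over $K(\bar a,b_*)$. So the projection $V\to Q\times X^{m-1}\times X^{m-1}$ is quasi-finite at $(\bar a,b,b)$, and it maps the divisor defined by $\mathfrak q$ onto a divisor. Extend $w$ to $E(\bar a,a)$; the extension is trivial on $K(\bar a,a)$. The reduction of $(a,b_*,b'_*)$ therefore has transcendence degree $2mn-1$, and each of its $2m$ members is generic in $X$. So the restriction of $w$ to $K(a,b_*,b'_*)$ is given by a horizontal divisor, and it is an atom by \eqref{all atoms}. Then its extension $w$ is an atom, and so is $w|_E$. This contradiction proves Proposition~\ref{null}.
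\end{proof}

\subsection{A function whose zeros and poles are null}

Let $L\supset B$ be a $p$-field, and let $D$ be a prime divisor of $X_L$ not defined over $B$. Let $y_0$ be a generic point of $D$ over $L$, in an abstract field extension, and choose $x_0$ with $(x_0,y_0)\in Z$. Then $y_0$ is generic in $X$ over $B$, so $(x_0,y_0)$ is generic in $Z$ over $B$. The locus $D'$ of $x_0$ over $L$ is a prime divisor, which we call a \emph{transform} of $D$. Each of $D,D'$ determines the other up to finitely many choices, so they are defined over the same algebraically closed fields between $B$ and $L$.

If $D$ is null, then so is $D'$. Indeed, realize the function field of $Z_L$ as $L(x,y)$ with $x,y$ realizations. The divisor of $Z_L$ with generic point $(x_0,y_0)$ gives a place lying above $D'$ in $L(x)$ and above $D$ in $L(y)$. If $D'$ gave an atom, then this place would be an atom, and so $D$ would give an atom.

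\begin{lemma}\label{function}
There are a $p$-field $L=\cl{\mathbf b_0,\mathbf b_1,\mathbf t_0,\mathbf t_1}$, with the four tuples independent, and $J\in L(X)^*$ such that
$$\dv(J)=D_{00}-D_{01}-D_{10}+D_{11}.$$
Here $D_{ij}$ is a sum of null divisors defined over $\cl{\mathbf b_i,\mathbf t_j}$, and some component of $D_{00}$ is defined neither over $\cl{\mathbf b_0}$ nor over $\cl{\mathbf t_0}$. Moreover, if $z$ is a realization outside $L$, then for almost every $K$-trivial $w$ the number $|J(z)|_w$ is the value at $J$ of the Gauss extension of $w|_L$.
\end{lemma}

\begin{proof}
Let $D$ be null over $T=\cl{t}$, where $t$ consists of independent realizations, and move $b$ so that it is independent from $t$. Since $B\cap T=K$, the divisor $D$ is not defined over $B$. Let $D'$ be a transform of $D$ over $\cl{b,t}$, with $(x_0,y_0)$ as above. It is null and not defined over $B$.

It is not defined over $T$ either. Indeed, $\trdeg(b,t,x_0,y_0)=\trdeg(b,t)+n-1$, and $b$ has transcendence degree $\trdeg(b)-n$ over $K(x_0,y_0)$. If $D'$ were defined over $T$, then $(x_0,y_0)$ would have transcendence degree at most $2n-2$ over $T$. The total would then be at most $\trdeg(b,t)+n-2$.

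Let $D(b,t)$ be a positive multiple of the sum of the conjugates of $D'$ over $K(b,t)$ which is rational over $K(b,t)$. Take independent copies $\mathbf b_0,\mathbf b_1$ of $b$ and $\mathbf t_0,\mathbf t_1$ of $t$, and put $D_{ij}=D(\mathbf b_i,\mathbf t_j)$. By homogeneity all their components are null. The theorem of the square \cite[Chapter~III]{Lan59} says that, for a family of divisors on a normal projective variety parametrized by a product of two varieties, the alternating sum at such generic parameters is principal. This gives $J$.

For the last assertion we check the three kinds of places in Corollary~\ref{normal form}. It is clear for Gauss extensions of places of $L$. At an atom $e^{-\ord_\fp}$ both numbers are $1$, because the components of $\dv(J)$ are null. Finally let $w$ be the Gauss extension of a place of $K(z)$. Let $\tau$ be a $K$-automorphism of $L$ exchanging $\mathbf b_0,\mathbf b_1$ and fixing $\mathbf t_0,\mathbf t_1$. Then $J\cdot\tau(J)$ has trivial divisor, so it lies in $L^*$. The place $w$ is $\tau$-invariant and trivial on $L$, so $|J(z)|_w=1$.
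\end{proof}

\subsection{Construction of a constant}

Keep $L$ and $J$ from Lemma~\ref{function}. Move $b$ so that it is independent from $L$, and put $L'=\cl{L,b}$. For a realization $x$ outside $L'$, let $y_1,\dots,y_d$ be the points with $(x,y_i)\in Z$. They are realizations outside $L$. Put
$$N(x)=\prod_{i=1}^dJ(y_i).$$

A power of $N$ is the norm of $J\circ\mathrm{pr}_2$ under $\mathrm{pr}_1:Z\to X$. We claim that this norm is a non-constant element of $L'(X)$. Let $C$ be the distinguished component of $D_{00}$, and let $C'$ be a transform of $C$. The order of the norm along $C'$ is a linear combination, with positive coefficients, of the orders of $J$ along the prime divisors having $C'$ as a transform. If one of these divisors were a component of $D_{01}$, then $C'$, and hence $C$, would be defined over $\cl{b,\mathbf b_0,\mathbf t_1}$. This field meets $\cl{\mathbf b_0,\mathbf t_0}$ in $\cl{\mathbf b_0}$, which contradicts the choice of $C$. The same argument excludes the components of $D_{10}$. So the norm vanishes along $C'$, and the claim is proved.

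Now take realizations $x,x'$ independent over $L'$, and let
$$\theta=N(x)/N(x').$$
Then $\theta$ lies in a $p$-field, and $\theta\notin K$ by the claim. For almost every $K$-trivial $w$, Lemma~\ref{function} shows that the $2d$ values of $J$ occurring in $\theta$ have the same absolute value. For almost every other $w$, Lemmas~\ref{local}(b) and~\ref{variance} give
$$\log|N(x)|_w=d\int\log|J|_{w|_L\otimes\xi}\,d\mu_v(\xi)=\log|N(x')|_w,\qquad v=w|_K.$$
So $|\theta|_w=1$ almost everywhere, and $\hgt(\theta)=0$. Since $K$ is non-archimedean by Lemma~\ref{variance}, the proof of Theorem~\ref{tech field} is complete. \qed

\section{Conclusion of the proof}\label{sec conclusion}

We use Hrushovski's group configuration theorem for algebraically closed fields \cite[Chapter~5, Theorem~4.5]{Pil96} in the following form. Let $L$ be algebraically closed, and let six tuples of transcendence degree $n$ over $L$, with total transcendence degree $3n$, be placed at the vertices of a complete quadrilateral. Assume that on each of the four lines, any two of the tuples are independent over $L$ and the third is algebraic over $L$ and these two. Then there are a connected algebraic group $G$ of dimension $n$ and independent generic points $\alpha,\beta$ such that $\alpha,\beta,\alpha\beta$ are interalgebraic over $L$ with the three tuples on a prescribed line. The theorem provides these data over an extension of $L$ independent from the six tuples; since $L$ is algebraically closed, they specialize to $L$.

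\begin{proof}[Proof of Theorem~\ref{tech group}]
Since $p$ is not trivial, there are a $p$-field $L$ and realizations $x,y,z$ outside $L$ which are pairwise independent over $L$, with each algebraic over $L$ and the other two. Let $(x',z')$ be a free copy of $(x,z)$ over $\cl{L,x,y}$ relative to $\cl{L,y}$. The locus of $(x,x')$ over $\cl{L,z,z'}$ is a plane curve; let $c$ generate its field of definition.

The pair $(x,x')$ has transcendence degree $2n$ over $L$ and $n$ over $L(c)$. By local modularity, $c$ has transcendence degree exactly $n$ over $L$ and lies in $\cl{L,x,x'}$. We have $z'\in\cl{L,z,c,x}$, and $x$ is independent from $(z,z',c)$ over $L$. So $z'\in\cl{L,z,c}$, and likewise $z\in\cl{L,z',c}$. Hence the lines
$$(x,y,z),\quad(x',y,z'),\quad(x,x',c),\quad(z,z',c)$$
form a configuration as above. We obtain $G/L$ and $\alpha,\beta,\alpha\beta$ interalgebraic over $L$ with $x,y,z$.

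Let $U$ be an algebraically closed GVF containing these data and infinitely many independent realizations. Let $P\subset G(U)$ be the set of images of $\alpha$ under the height-preserving $L$-embeddings $\cl{L,x}\to U$. Define $P'$ and $P''$ in the same way from $\beta$ and $\alpha\beta$. In the rest of the proof, independence and genericity are over $L$. Two such embeddings with independent images extend to an embedding of $\cl{L,x,y}$, which preserves heights by homogeneity. So for independent pairs taken from $\alpha_1\in P$, $\beta_1\in P'$ and $\gamma_1\in P''$, we have
$$\alpha_1\beta_1\in P'',\qquad\alpha_1^{-1}\gamma_1\in P',\qquad\gamma_1\beta_1^{-1}\in P.$$
If $\alpha_1,\alpha_2,\alpha_3\in P$ are independent, choose $\beta_1\in P'$ independent from them. These rules give $\alpha_1\alpha_2^{-1}\alpha_3\beta_1\in P''$, and then
\begin{equation}\label{heap}
\alpha_1\alpha_2^{-1}\alpha_3\in P.
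\end{equation}

Let $\xi,\alpha_1,\dots,\alpha_4\in P$ be independent, and put $g=\alpha_1\alpha_2^{-1}$ and $g'=\alpha_3^{-1}\alpha_4$. By \eqref{heap}, $g\xi g'\in P$. The locus of $(\xi,g\xi g')$ over $\cl{L,\alpha_1,\dots,\alpha_4}$ determines $(g,g')$ modulo the centre $Z(G)$. So its field of definition has transcendence degree $2n-\dim Z(G)$ over $L$. By Lemma~\ref{transfer}, $G$ is commutative. We write it additively from now on.

Next, let $\alpha_1,\alpha_2,\alpha_3\in P$ be arbitrary, except that $\alpha_1-\alpha_2+\alpha_3$ is generic. Let $\delta,\delta'$ be two differences formed from four further elements of $P$, independent over all of these. By \eqref{heap}, the points
$$\alpha_1+\delta,\qquad\alpha_2+\delta+\delta',\qquad\alpha_3+\delta'$$
lie in $P$. They are independent, because their alternating sum is generic and the first and last are independent generic points over it. Applying \eqref{heap} again gives
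\begin{equation}\label{heap 2}
\alpha_1-\alpha_2+\alpha_3\in P.
\end{equation}

Let $\Gamma=P-P$. For $\xi\in P$ independent from $\alpha_1,\dots,\alpha_4\in P$ we have
$$(\alpha_1-\alpha_2)-(\alpha_3-\alpha_4)=(\alpha_1-\alpha_2+\xi)-(\alpha_3-\alpha_4+\xi),$$
so $\Gamma$ is a subgroup by \eqref{heap 2}. It has bounded height, since all points of $P$ have the same height and subtraction is a morphism. It contains infinitely many independent generic points.

Fix $\alpha_0\in P$ and let $L_1=\cl{L,\alpha_0}$, which is a $p$-field. If $\gamma\in\Gamma$ is generic over $L_1$, then $\alpha_0+\gamma\in P$ by \eqref{heap 2}. So there is a realization $x_\gamma$ such that $(\alpha_0+\gamma,x_\gamma)$ has the type of $(\alpha,x)$ over $L$. This pair is independent from $L_1$ over $L$, so its type over $L_1$ does not depend on $\gamma$, by Corollary~\ref{unique}. The theorem follows, with $L_1$ in place of $L$.
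\end{proof}

This completes the proof of Theorem~\ref{main}. It remains to prove the characterization of minimal types.

\begin{proof}[Proof of Theorem~\ref{criterion}]
Assume that $p$ is minimal. Then $K(x)$ is small by Theorem~\ref{tech small}. Suppose that an infinite set of realizations in an algebraically closed GVF $U$ is not Zariski dense. From it choose a sequence which is generic in a positive-dimensional component of its closure. A subsequence converges to a non-algebraic extension of $p$ to $U$. Its locus is a proper subvariety, so it differs from the type of a free copy. This contradicts minimality.

Conversely, assume the two conditions, and let $L\supset K$ be an algebraically closed GVF. Fix a generic sequence of $K$-points which converges over $L$ to an extension $q_0$ of $p$; then $q_0$ is non-algebraic. Let $q$ be any non-algebraic extension of $p$ to $L$. Choose an existentially closed $U\supset L$ containing a sequence of distinct realizations of $q$. By hypothesis this sequence is generic in the locus of $p$.

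Subsequences of our two sequences converge over $U$. They give two GVF structures on the function field of this locus over $U$, which extend $q_0$ and $q$ respectively. The tuples $s_k$ witnessing the smallness of $K(x)$ have the same heights for both. Applying \eqref{converge} with $U$ in place of $K$ shows that the two structures are equal. Hence $q=q_0$, and $p$ is minimal. When the locus is a curve, the density condition is automatic.
\end{proof}

\end{document}
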